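\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mat}{\mathsf M}
\newcommand{\KK}{\mathit{KK}}
\newcommand{\uK}{\underline K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{examp}[theor]{Example}
\numberwithin{equation}{section}

\begin{document}
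\title[$C^*$-algebras with Hausdorff primitive ideal space]{Classification of $\cZ$-stable $C^*$-algebras with Hausdorff primitive ideal space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to stable isomorphism, all separable nuclear $\cZ$-stable $C^*$-algebras whose primitive ideal space $X$ is Hausdorff. The invariant consists of the $\KK_X$-class of the algebra, its tracial completion, and the class of the map between them. Neither the dimension of $X$ nor the type of the fibers is restricted, and the UCT is not assumed. We reduce the invariant to $\KK_X$ and traces for unital algebras whose stably finite fibers satisfy the UCT and have torsion $K_1$, and show that this reduction fails in general. We also extend the classification of Gabe and Ruiz by ideal-related $K$-theory with coefficients to all totally disconnected compact metrizable spaces and all classifiable fibers of real rank zero.
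\end{abstract}
\maketitle

\section{Introduction}

A $C^*$-algebra with Hausdorff primitive ideal space $X$ is the section algebra of a continuous field of simple $C^*$-algebras, which need not be locally trivial anywhere. When the algebra absorbs $\cO_\infty$, Kirchberg's theorem \cite{Ki,G3} classifies it by the parametrized Kasparov theory $\KK_X$. Purely $K$-theoretic classifications of fields of Kirchberg algebras are known over zero-dimensional spaces \cite{DP} and, under further hypotheses, over the interval (see for example \cite{BD}). Gabe and Ruiz \cite{GR} allowed finite and infinite fibers to occur together. They took $X$ to be the one-point compactification $\widetilde\N$ of $\N$, and each fiber to be an AF-algebra or a UCT Kirchberg algebra. Since then the unital simple separable nuclear $\cZ$-stable algebras satisfying the UCT have been classified (see \cite{CGSTW} for a proof and the history), and Schafhauser \cite{S2} has proved an isomorphism theorem for such algebras without the UCT.

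Here we treat an arbitrary second countable locally compact Hausdorff space $X$ and arbitrary separable nuclear $\cZ$-stable algebras with primitive ideal space $X$. Purely infinite, stably finite and stably projectionless fibers may all occur in the same field. We attach to such an algebra $A$ a tracial completion $\alpha_A\colon A\to M_A$, which for unital $A$ is the one introduced by Ozawa \cite{Oz}. Our main result, Theorem~\ref{t:main}, says that for stable $A$ and $B$, a $\KK_X$-equivalence $\kappa$ and an isomorphism $\Theta\colon M_A\to M_B$ are induced by an isomorphism $A\to B$, up to an inner automorphism of $M_B$, if and only if
\begin{equation}\label{e:comp}
(\alpha_B)_*\kappa=[\Theta\circ\alpha_A]\quad\text{in }\KK_X(A,M_B).
\end{equation}

For unital algebras, $M_A$ is determined by the traces \cite{TC}. We show that \eqref{e:comp} may then be replaced by the usual pairing of $K_0$ with traces in each fiber, provided the stably finite fibers satisfy the UCT and have torsion $K_1$ (Theorem~\ref{t:pairing}). In particular, unital $\cZ$-stable fields of AF-algebras and Kirchberg algebras over any compact metrizable space are classified by $\KK_X$, the class of the unit, and the order on $K_0$ of the fibers. The pairing does not suffice in general, even over $\widetilde\N$ (Example~\ref{ex}). Finally, Theorem~\ref{t:zero} keeps the invariant of \cite[Theorem~5.2]{GR} and contains that theorem. It allows any totally disconnected compact metrizable base and any classifiable or elementary fibers of real rank zero, and has a separate, short proof.

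The closest precedent for \eqref{e:comp} is the tracial compatibility in Gardella's classification of strongly outer amenable actions on unital simple algebras \cite{Gar}. Like that work, we follow the trace-kernel strategy of \cite{S1,CGSTW}, lift a map defined on the tracial completion, and finish with the rigidity argument of \cite{S2}. We claim no novelty in the unital simple case. The lifting theorems in these papers require a simple stably finite codomain and do not preserve a $C_0(X)$-structure. We replace them by a $C_0(X)$-linear absorption theorem, and we use a cone over $\cO_2$ to pass between the finite and the infinite part of $X$. Working with paths rather than sequences lets us prescribe the $\KK_X$-class exactly. For simple algebras, a different common treatment of the finite and infinite cases is given in \cite{BG}.

We leave two questions open. We do not decide whether, in general, the right side of \eqref{e:comp} depends only on the map that $\Theta$ induces on traces. Nor do we show that $M_A$ is determined by the cone of traces when $A$ has no full projection.

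\section{Preliminaries}

In this section we define the invariant and collect the results that we quote. We write $D^+$ for $D$ with a new unit adjoined, $\mathcal M(D)$ for the multiplier algebra, $\precsim$ for Cuntz subequivalence, and $d_\tau$ for the rank function of a trace $\tau$.

\subsection{$C^*$-algebras over Hausdorff spaces}

Let $X$ be a second countable locally compact Hausdorff space, with one-point compactification $X\cup\{\infty\}$. An \emph{$X$-algebra} is a $C(X\cup\{\infty\})$-algebra. \emph{All $*$-homomorphisms, completely positive maps and representations of $X$-algebras are assumed to be linear over this ring.} We write $A(V)$ for the ideal over an open set $V$, $A(K)$ for the quotient over a closed set $K$, and $\|a\|_x$ for the norm in the fiber $A(x)$. The function $x\mapsto\|a\|_x$ is upper semicontinuous and has supremum $\|a\|$. The algebra is \emph{tight} if its structure map identifies $\mathrm{Prim}(A)$ with $X$. Then the fibers over $X$ are simple and the norm functions are continuous.

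Let $\cH(X)$ be the class of separable, nuclear, $\cZ$-stable, tight $X$-algebras. We use three facts about a separable $\cZ$-stable $C^*$-algebra $D$.

\begin{itemize}
\item[(Z1)] In the Cuntz semigroup, $(k+1)[a]\le k[b]$ implies $a\precsim b$. If $D$ is exact, $b$ is full, and $d_\tau(a)<d_\tau(b)$ for all nonzero densely finite lower semicontinuous traces $\tau$, then $a\precsim b$. See \cite[Theorem~4.5]{R1} and \cite[Proposition~6.2]{ERS}.
\item[(Z2)] If $D$ is unital, full projections over $D$ with the same $K_0$-class are Murray--von Neumann equivalent \cite{J}.
\item[(Z3)] The first factor embedding $D\to D\otimes\cZ$ is asymptotically unitarily equivalent to an isomorphism \cite{DW}.
\end{itemize}

\subsection{The tracial completion}

Let $B\in\cH(X)$. For compact $K\subseteq X$ fix a full positive element $h_K$ in the Pedersen ideal of $B(K)$. Let $T_K(B)$ be the set of densely finite lower semicontinuous traces $\tau$ on $B(K)$ with $\tau(h_K)=1$, regarded also as traces on $B$. It is convex, and compact for pointwise convergence on the Pedersen ideal. Each extreme point factors through a fiber, as one sees by writing $\tau=\tau(f\,\cdot)+\tau((1-f)\,\cdot)$. By compactness, the set $F$ of points whose fiber has a nonzero densely finite trace is closed. Put $U=X\setminus F$. By the Krein--Milman theorem every $\tau\in T_K(B)$ vanishes on $B(U)$, and $B(U)$ is traceless.

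For $\tau\in T_K(B)$ and $b\in B$ put
\[
\mu_\tau(b)=\inf_{s>0}\big(s+\tau((|b|-s)_+)\big).
\]
This is the norm of $L^1(\tau)+L^\infty(\tau)$; see \cite{FK}. Thus it is a seminorm, $\mu_\tau(b^*)=\mu_\tau(b)\le\|b\|$, and $\mu_\tau(cbc')\le\|c\|\mu_\tau(b)\|c'\|$ for multipliers $c,c'$. It is continuous in $\tau$: this is clear for $(|b|-\eps)_+$ and follows for $b$ by uniform approximation. Put
\[
\mu_K=\sup_{\tau\in T_K(B)}\mu_\tau,\qquad \mu=\sum_{n\ge1}2^{-n}\mu_{K_n},
\]
where $\sup\emptyset=0$ and $(K_n)$ is an increasing sequence of compact sets whose interiors cover $X$. Changing $h_K$ replaces $\mu_K$ by an equivalent seminorm. Likewise, $*$-homomorphisms between members of $\cH(X)$ are bounded for each $\mu_K$, since they preserve Pedersen ideals.

\begin{defin}
Let $B_\infty=C_b(\R_+,B)/C_0(\R_+,B)$. Let $\widehat B\subseteq B_\infty$ be the $C^*$-algebra of paths that are $\mu$-Cauchy as $t\to\infty$, and let $J=J_B$ consist of the paths with $\mu(b_t)\to0$. The \emph{tracial completion} of $B$ is $M_B=\widehat B/J$. We write $q\colon\widehat B\to M_B$ for the quotient map, $\iota\colon B\to\widehat B$ for the inclusion of constant paths, and $\alpha_B=q\iota$. An \emph{isomorphism} $M_A\to M_B$ is a $*$-isomorphism of $X$-algebras that is a $\mu$-homeomorphism of the unit balls.
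\end{defin}

Note that $J$ is an ideal of $\mathcal M(B)_\infty$, and that the unit ball of $M_B$ is the Hausdorff $\mu$-completion of the unit ball of $B$. The seminorms $\mu_\tau$ extend to $M_B$ and remain continuous in $\tau$. The construction is functorial and independent of the choices. If $B$ is unital and $h_X=1$, then $\mu_\tau(b)=\tau(|b|)$, so $M_B$ is the usual completion in the uniform $2$-norm.

\subsection{Extensions and $\KK_X$}

We write $\KK_X$ for Kasparov's theory of $X$-algebras. For a nonseparable second variable we take the inductive limit over its separable $X$-subalgebras. Let $A$ be separable, nuclear and tight. For an extension $0\to I\to E\xrightarrow{p}A\to0$ of separable $X$-algebras, let $H=\ell^2\otimes I$. Given a representation $\sigma$ of $A$ on the Hilbert module $H$, define operators on $E\oplus H$ by
\[
j(m)=m\oplus\sigma(p(m))\quad(m\in E),\qquad E^\sigma=j(E)+\K(I\oplus H).
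\]
Then $E^\sigma$ is an extension of $A$ by $\K(I\oplus H)$, namely the sum of $E$ and a split extension. Its quotient map is again denoted by $p$. We use the following facts.

\begin{itemize}
\item[(K1)] $\KK_X(A,\cdot)$ agrees with $E$-theory over $X$ \cite[Theorem~5.4]{DM}. In particular it has six-term and Mayer--Vietoris sequences for all extensions.
\item[(K2)] Every element of $\KK_X(A,I)$ is the class $[\sigma_+,\sigma_-]$ of a Cuntz pair of representations on $H$. If two splittings $s_0,s_1\colon A\to E$ have $[s_0,s_1]=0$ in $\KK_X(A,I)$, then for some $\sigma$ there is a continuous path of unitaries $u_r\in1+\K(I\oplus H)$ with $u_rj(s_0(a))u_r^*\to j(s_1(a))$ for all $a$. This is the ideal-related stable uniqueness theorem; see \cite[Sections~12 and~13]{G3} or \cite[Theorem~C]{Sz}.
\item[(K3)] The map $p$ has a completely positive contractive section \cite{G2}, so the extension has a class in $\KK^1_X(A,I)$. If this class is zero, then $E^\sigma$ splits for some $\sigma$. This is Kasparov's identification of $\KK^1$ with invertible extensions \cite[17.6]{Bl}, in its version over $X$ \cite{Ki}.
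\end{itemize}

\begin{lemma}\label{l:split}
If $\xi\in\KK_X(A,E)$ and $p_*\xi=[\id_A]$, then there are $\sigma$ and a splitting $s\colon A\to E^\sigma$ with $[s]=j_*\xi$.
\end{lemma}

\begin{proof}
The pullback of the extension along $p$ splits, so the product of $[p]$ with the class of the extension is zero. Multiplying by $\xi$ shows that the class itself is zero. By (K3) there is a splitting $s_0\colon A\to E^{\sigma_0}$. By (K1), $j_*\xi-[s_0]$ comes from a class $[\sigma_+,\sigma_-]\in\KK_X(A,I)$. Take $\sigma=\sigma_0\oplus\sigma_-$ and $s=s_0\oplus\sigma_+$. Then $[s]-[s_0\oplus\sigma_-]$ is the image of $[\sigma_+,\sigma_-]$, as required.
\end{proof}

\subsection{Structural properties of the path algebra}

\emph{From here through Theorem~\ref{t:main}, $A$ and $B$ are stable members of $\cH(X)$, and $a_0\in A$ is a strictly positive contraction.}

\begin{lemma}\label{l:diag}
Let $D\subseteq B_\infty$ be a separable $C^*$-subalgebra.
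\begin{itemize}
\item[(1)] Let $r\mapsto w_i(r)$, $i\in\N$, be bounded continuous paths in $J$. If countably many $*$-polynomials with coefficients in $\mathcal M(B)_\infty$ tend to zero along these paths as $r\to\infty$, then they have a common zero $(w_i)$ with all $w_i\in J$.
\item[(2)] Some positive contraction $e\in J$ commutes with $D$ and is a unit for $D\cap J$.
\item[(3)] $\mathcal M(B)_\infty$ contains a unital copy of $\cZ$ commuting with $D$. It also contains isometries $S_1,S_2,\dots$ with orthogonal ranges and $DS_k=0$.
\item[(4)] In the Cuntz semigroup of $B_\infty$, $(k+1)[a]\le k[b]$ implies $a\precsim b$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Lift $w_i$ to a bounded continuous map $r\mapsto w_i(r,\cdot)$ into $C_b(\R_+,B)$, and lift the coefficients. Fix $\eps>0$, an index $i$, a polynomial $P$ and a compact interval of values of $r$. By equicontinuity, $\mu(w_i(r,t))<\eps$ and $\|P(w(r,t))\|<\|P(w(r))\|+\eps$ on this interval for all large $t$. Hence the paths $t\mapsto w_i(r(t),t)$ work if $r(t)$ tends to infinity continuously and slowly enough.

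(2) Apply (1) to a linearly interpolated quasicentral approximate unit of $D\cap J$, using positive contractive lifts.

(3) By (Z3) there is a point-norm continuous path of unital embeddings $\cZ\to\mathcal M(B)$ that asymptotically commute with $B$. By stability there is a norm continuous path of isometries $S(t)\in\mathcal M(B)$ with $bS(t)\to0$ for $b\in B$. Run both paths fast enough for a dense sequence in $D$. Then multiply $S$ on the right by constant isometries with orthogonal ranges.

(4) The inequality holds over some separable $D$. Apply (Z1) in $D\otimes\cZ$ and use the map $D\otimes\cZ\to B_\infty$ given by (3).
\end{proof}

\section{Uniqueness Theorem}

In this section we show that a sufficiently large $*$-homomorphism into $B_\infty$ absorbs every representation with coefficients in $J$. The uniqueness theorem follows from this, and so will the existence theorem.

\begin{defin}
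A completely positive contractive order zero map $\lambda\colon A\to B_\infty$ is \emph{large} if $ge\precsim\lambda(a)$ whenever $e\in J_+$, $g\in C_c(X)_+$, and $a\in A_+$ is nonzero at every point of $\supp g$.

Let $0\to I\to E\xrightarrow{p}A\to0$ be a separable extension. A $*$-homomorphism $\pi\colon E\to B_\infty$ is \emph{ample} if $\pi(I)\subseteq J$ and there is a large $\lambda$ with
\[
\pi(m)\lambda(a)=\lambda(p(m)a)\qquad(m\in E,\ a\in A).
\]
The case $E=A$ is included.
\end{defin}

Since $B$ is stable, each positive matrix over $J$ is Cuntz equivalent to an element of $J$. So largeness also applies to $e\in\Mat_n(J)_+$.

\begin{lemma}\label{l:large}
Let $\lambda\colon A\to B_\infty$ be completely positive, contractive and of order zero.
\begin{itemize}
\item[(1)] Suppose that $\lambda(a_0)$ is represented by $(b_t)$ and that, for each compact $K$, the numbers $\|b_t\|_x$ and $\mu_\tau(b_t)$ are bounded away from zero for $x\in K$, $\tau\in T_K(B)$ and large $t$. Then $\lambda$ is large.
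\item[(2)] If $\lambda$ is large and $z$ is a nonzero positive contraction in a unital copy of $\cZ$ commuting with $\lambda(A)$, then $z\lambda$ is large.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $g\in C_c(X)_+$ and put $K=\supp g$. We first show that in both cases there is $\eps>0$ with
\begin{equation}\label{e:dom}
ge\precsim\lambda((a_0-\eps)_+)\qquad\text{for all }e\in J_+.
\end{equation}
In case (2), take $\eps<\min_{x\in K}\|a_0\|_x$.

In case (1), the lower bounds persist for $\lambda((a_0-\eps)_+)$ when $\eps$ is small. Let $b$ now be a path of positive contractions representing this element, with lower bound $2\delta$ over $K$. Then $\tau((b_t-\delta)_+)\ge\delta$ for $\tau\in T_K(B)$ and large $t$. Represent $e$ by a positive path and let $\eta>0$. Then $\tau((e_t-\eta/2)_+)\to0$ uniformly on $T_K(B)$.

Consider $C_n=C([n-1,n+1],B(K))$ for large $n$. The element $(b-\delta)_+$ is full in $C_n$. The extremal traces of $C_n$ normalized at $h_K$ factor through point evaluations, so the Krein--Milman theorem gives
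\[
d_\tau((e-\eta)_+)\le\tfrac2\eta\,\tau((e-\eta/2)_+)<\delta\le d_\tau((b-\delta)_+)
\]
for every normalized trace $\tau$ of $C_n$. By (Z1), $(e-\eta)_+\precsim(b-\delta)_+$ in $C_n$. Hence there is $r_n\in C_n$ with $r_n^*br_n=(e-2\eta)_+$ and $\|r_n\|^2\le\sup_t\|e_t\|/\delta$. Lift $r_n$ to $C([n-1,n+1],B)$ without increasing its norm, and multiply it by $(gk_n)^{1/2}$, where $(k_n)$ is the piecewise linear partition of unity of $\R_+$. Summing separately over even and odd $n$ gives $r,r'\in B_\infty$ with $r^*br+r'^*br'=g(e-2\eta)_+$. Thus $[ge]\le2[b]$. Applying this to $e\oplus e\oplus e$ and using Lemma~\ref{l:diag}(4) proves \eqref{e:dom}.

Now let $a\in A_+$ be nonzero on $K$. In case (1), choose a commuting copy of $\cZ$ and put $z=1$. The element $g(a_0-\eps)_+\otimes1$ belongs to the Pedersen ideal of the ideal of $A\otimes\cZ$ generated by $a\otimes z$. Its class is therefore at most $k[a\otimes z]$ for some $k$. The map $a'\otimes z'\mapsto z'\lambda(a')$ has order zero, so it preserves Cuntz subequivalence \cite{WZ}. By \eqref{e:dom},
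\[
(k+1)[g^2e]\le[\lambda(g(a_0-\eps)_+)]\le k[z\lambda(a)].
\]
As $[g^2e]=[ge]$, Lemma~\ref{l:diag}(4) gives $ge\precsim z\lambda(a)$.
\end{proof}

The next lemma is a form of property (SI) over $X$. Its local step is the excision argument of Kirchberg and of Matui and Sato \cite{MS}. The local solutions are made orthogonal inside $\cZ$, which is why the dimension of $X$ plays no role.

\begin{lemma}\label{l:si}
Let $\pi\colon E\to B_\infty$ be ample with respect to $\lambda$. Let $z$ be a nonzero positive element of a unital copy of $\cZ$ commuting with $\pi(E)$ and $\lambda(A)$. Let $\rho\colon A\to\Mat_n(J)$ be completely positive, $\cF\subseteq E$ finite and $\eps>0$. Then there is a row $s$ of length $n$, with entries in the closed span of $z\lambda(A)J$, such that
\[
\|s^*\pi(m)s-\rho(p(m))\|\le4\eps\qquad(m\in\cF).
\]
\end{lemma}

\begin{proof}
Fix $x\in X$ and a pure state $\omega$ of $A(x)$. This algebra is simple, nuclear and nonelementary. By nuclearity, the map induced by $\rho$ on the fiber approximately factors through a matrix algebra $\Mat_N$. By Glimm's lemma, the map into $\Mat_N$ is approximately a compression of the GNS representation of $\omega$. So there are $c_1,\dots,c_N\in A$ and a positive $\beta=[\beta_{il}]\in\Mat_N(\Mat_n(J))$ with
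\[
\Big\|\rho(a)-\sum_{i,l}\omega(c_i^*ac_l)\beta_{il}\Big\|_x<\eps\qquad(a\in p(\cF)).
\]
By excision \cite{AAP} and functional calculus, there are positive contractions $h,h'\in A$ with $hh'=h'$, $\|h'\|_x\ne0$ and
\[
\|h(c_i^*ac_l-\omega(c_i^*ac_l))h\|_x<\frac{\eps}{N^2(\|\beta\|+1)}\qquad(a\in p(\cF)).
\]
Both estimates hold, and $h'$ is nonzero, on an open neighborhood of $x$. Choose $g\colon X\to[0,1]$ continuous, compactly supported in this neighborhood, and equal to $1$ on a smaller open neighborhood $V$ of $x$.

Let $z'\in\cZ$ be any nonzero positive contraction. By Lemma~\ref{l:large}(2), $g\beta\precsim z'\lambda(h')$. So there are rows $w_1,\dots,w_N$ of length $n$, with entries in $\overline{z'\lambda(h')J}$, such that $\|w_i^*w_l-g\beta_{il}\|<\min(1,\eps/N^2)$. Let a tilde denote a lift to $E$. Then $\pi(I)w_i=0$ and $\pi(\tilde h)w_i=w_i$. In particular $a\mapsto w_i^*\pi(\tilde a)w_l$ is a well-defined $C_0(X)$-linear map of norm at most $\|\beta\|+1$. It follows that $s'=\sum_i\pi(\tilde c_i)w_i$ satisfies
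\[
\|s'^*\pi(m)s'-\rho(p(m))\|_y<3\eps\qquad(m\in\cF,\ y\in V).
\]
The set $V$ does not depend on $z'$.

Outside some compact set we have $\|\rho(p(m))\|_y<\eps$ for $m\in\cF$. Cover this compact set by finitely many sets $V_k$ as above. Choose $g_k\in C_c(V_k)_+$ with $\sum g_k^2\le1$, and with equality on the compact set. Choose pairwise orthogonal nonzero positive contractions $z_k\in\overline{z\cZ z}$, and let $s_k$ be the row obtained from $V_k$ and $z_k$. Then $s_k^*\pi(E)s_l=0$ for $k\ne l$, so $s=\sum g_ks_k$ satisfies the required estimate in every fiber.
\end{proof}

\begin{propo}\label{p:absorb}
Let $\pi\colon E\to B_\infty$ be ample and let $\sigma$ be a representation of $A$ on $H=\ell^2\otimes I$. Then there is an ample $\pi^\sigma\colon E^\sigma\to B_\infty$ with $\pi^\sigma j=\pi$.
\end{propo}

\begin{proof}
Let $\lambda$ witness that $\pi$ is ample. Apply Lemma~\ref{l:diag}(3) to $C^*(\pi(E),\lambda(A))$, and choose pairwise orthogonal nonzero positive contractions $z_0,z_1,\dots\in\cZ$. Let $(\xi_i)$ and $(m_i)$ be dense sequences in $H$ and $E$. Extend $\pi$, $p$ and $\sigma$ unitally, and define completely positive maps
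\[
\rho_k\colon A^+\to\Mat_k(J),\qquad\rho_k(a)=\big[\pi(\langle\xi_i,\sigma(a)\xi_l\rangle)\big]_{i,l\le k}.
\]

Fix $k\ge1$. Take $u$ far out in an approximate unit of $A$, with positive lift $\tilde u\in E$. Apply Lemma~\ref{l:si} to $\rho_k|_A$, $z_k$ and $\tilde u\{1,m_1,\dots,m_k\}\tilde u$ to obtain a row $s$. By stability there is a row $s'$ with entries in $S_kJ$ and $s'^*s'=\rho_k(1-u^2)$. With suitable tolerances, $w^{(k)}=\pi(\tilde u)s+s'$ satisfies
\[
\|w^{(k)*}\pi(m)w^{(k)}-\rho_k(p(m))\|<1/k\qquad(m=1,m_1,\dots,m_k).
\]
Moreover $z_0\lambda(A)w^{(k)}=0$, and $w^{(k)*}\pi(E^+)w^{(k')}=0$ for $k\ne k'$.

Extend these rows by zeros and join them by the paths $\cos(r)w^{(k)}+\sin(r)w^{(k+1)}$, $0\le r\le\pi/2$. There are no cross terms, so Lemma~\ref{l:diag}(1) gives $w_i\in J$ with $z_0\lambda(A)w_i=0$ and $w_i^*\pi(m)w_l=\pi(\langle\xi_i,\sigma(p(m))\xi_l\rangle)$ for all $m\in E^+$. Thus $\xi_i\mapsto w_i$ extends continuously to a map $W\colon H\to J$ with
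\[
W(\xi)^*\pi(m)W(\xi')=\pi(\langle\xi,\sigma(p(m))\xi'\rangle)\qquad(m\in E^+).
\]
Expanding squares shows that $W$ is linear, that $W(\xi c)=W(\xi)\pi(c)$ for $c\in I$, and that $\pi(m)W(\xi)=W(\sigma(p(m))\xi)$. In particular $\pi(I)W(H)=0$.

Extend $W$ to $I\oplus H$ by $W(c,\xi)=\pi(c)+W(\xi)$. Then $W(\zeta)^*W(\zeta')=\pi(\langle\zeta,\zeta'\rangle)$ and $\pi(m)W(\zeta)=W(j(m)\zeta)$. The first identity gives a $*$-homomorphism $W_*\colon\K(I\oplus H)\to J$ sending $\zeta\langle\zeta',\cdot\rangle$ to $W(\zeta)W(\zeta')^*$, and $W_*j=\pi$ on $I$. By the second identity, $\pi^\sigma(j(m)+c)=\pi(m)+W_*(c)$ defines a $*$-homomorphism on $E^\sigma$. The large map $z_0\lambda$ is orthogonal to the range of $W_*$, so it witnesses that $\pi^\sigma$ is ample.
\end{proof}

The use of Jiang's work to remove the stabilization in the next proof is modeled on \cite[Theorem~5.15]{CGSTW}.

\begin{theor}\label{t:uniq}
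Let $\phi,\psi\colon A\to B_\infty$ be ample $*$-homomorphisms that agree modulo $J$. If $[\phi,\psi]=0$ in $\KK_X(A,J)$, then $\psi=\Ad(u)\phi$ for a unitary $u\in1+J$.
\end{theor}

\begin{proof}
Choose a separable $X$-subalgebra $I\subseteq J$ that is invariant under multiplication by $\phi(A)$, contains the range of $\phi-\psi$, and satisfies $[\phi,\psi]=0$ in $\KK_X(A,I)$. The extension $E=\{(\phi(a)+c,a):a\in A,\ c\in I\}$ has splittings $(\phi,\id)$ and $(\psi,\id)$. Let $\sigma$ and $u_r$ be given by (K2).

The map $\pi\colon E\to\Mat_2(B_\infty)$, $\pi(b,a)=b\oplus\phi(a)$, is ample because its second summand is. Apply $\pi^\sigma$ to the path $u_r$ and use Lemma~\ref{l:diag}(1). This gives a unitary in $1+\Mat_2(J)$ conjugating $\phi\oplus\phi$ to $\psi\oplus\phi$. In the same way, $\phi\oplus\psi$ is conjugate to $\psi\oplus\psi$.

Let $C$ be the commutant of $(\phi\oplus\psi)(A)$ in $\Mat_2(J^+)$, and put $P=1\oplus0$ and $Q=0\oplus1$. We have shown that $P\oplus P\sim Q\oplus P\sim Q\oplus Q$ over $C$, hence over a separable unital subalgebra $C_0$. As $P+Q=1$, both projections are full in $C_0$, and they have the same $K_0$-class. By (Z2), $P\otimes1\sim Q\otimes1$ in $C_0\otimes\cZ$.

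The lower left entry of an implementing partial isometry is a unitary $w\in J_0^+\otimes\cZ$, for some separable $J_0\subseteq J$, with $w(\phi(a)\otimes1)=(\psi(a)\otimes1)w$. Let $z\in\cZ$ be its image modulo $J_0\otimes\cZ$. Then $w(1\otimes z^*)\in1+J_0\otimes\cZ$ satisfies the same relation. Map it into $1+J$ by means of a copy of $\cZ$ commuting with $J_0$, $\phi(A)$ and $\psi(A)$.
\end{proof}

\section{Existence Theorem}

\subsection{Lifting maps into the tracial completion}

Call a $*$-homomorphism $\theta\colon A\to M_B$ \emph{tracially full} if $\mu_\tau\circ\theta\ne0$ for all compact $K$ and all $\tau\in T_K(B)$. If $\Theta\colon M_A\to M_B$ is an isomorphism, then $\Theta\alpha_A$ is tracially full, because it maps the unit ball of $A$ onto a $\mu$-dense subset of the unit ball of $M_B$. Put
\[
E_\theta=\{(b,a)\in\widehat B\oplus A:q(b)=\theta(a)\}.
\]
This is an extension of $A$ by $J$, whose splittings correspond to the lifts of $\theta$.

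\begin{theor}\label{t:lift}
Let $\theta$ be tracially full, and let $\xi\in\KK_X(A,E_\theta)$ satisfy $p_*\xi=[\id_A]$. Then $\theta$ has an ample lift $\phi\colon A\to\widehat B$ with $[(\phi,\id)]=\xi$.
\end{theor}

\begin{proof}
Choose a separable $X$-subalgebra $E_1\subseteq E_\theta$ that maps onto $A$ and such that $\xi$ comes from some $\xi_1\in\KK_X(A,E_1)$. Let $\pi_1\colon E_1\to\widehat B$ be the first coordinate map. Apply Lemma~\ref{l:diag} to $\pi_1(E_1)$ to obtain $e\in J$ and an isometry $S$. For $a\in A$ with lift $\tilde a\in E_1$, put
\[
\lambda_1(a)=(1-e)\pi_1(\tilde a).
\]
This is a well-defined order zero lift of $\theta$, and $\pi_1(m)\lambda_1(a)=\lambda_1(p(m)a)$. It may be too small over $U$, and we correct this without changing the $\KK_X$-class.

Let $(b_t)$ be a positive path representing $\lambda_1(a_0)$. The function $\tau\mapsto\mu_\tau(\theta(a_0))$ is continuous and strictly positive on $T_{K_n}(B)$, and it is the uniform limit of $\mu_\tau(b_t)$. So there are $\delta_n>0$ and $t_n\nearrow\infty$ with $\mu_\tau(b_t)>\delta_n$ for $t\ge t_n$ and $\tau\in T_{K_n}(B)$. In particular $\|b_t\|_x>\delta_n$ for $t\ge t_n$ and $x\in F\cap K_n$. Hence
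\[
L=\bigcup_n\{(x,t)\in K_n\times[t_n,\infty):\|b_t\|_x\le\delta_n\}
\]
lies in $U\times\R_+$, and its part over any compact time interval is compact. Choose continuous functions $f,f'\colon X\times\R_+\to[0,1]$ with $f'=1$ on $L$ and $ff'=f'$, such that $\supp f$ has these same two properties.

The traceless algebra $B(U)$ is $\cO_\infty$-stable \cite[Theorem~5.2]{R1}. Kirchberg's ideal-related $\cO_2$-embedding theorem \cite{Ki,G1} therefore gives a $*$-homomorphism $\chi\colon A(U)\otimes\cO_2\to B(U)$ that is injective on every fiber. Define $\pi_2$ on the cone $C_0((0,1])\otimes A\otimes\cO_2$ and $\lambda_2$ on $A$ by the paths
\[
\pi_2(k\otimes c)_t=S_t\,\chi\big(k(f(\cdot,t))c\big)S_t^*,\qquad
\lambda_2(a)_t=S_t\,\chi\big(f'(\cdot,t)a\otimes1\big)S_t^*.
\]
These paths lie in $B(U)$, so both maps take values in $J$. Let
\[
E=\{(m,c)\in E_1\oplus C_0((0,1],A\otimes\cO_2):c(1)=p(m)\otimes1\},
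\]
an extension of $A$, and put $\pi(m,c)=\pi_1(m)+\pi_2(c)$ and $\lambda=\lambda_1+\lambda_2$. Both sums are orthogonal. Since $ff'=f'$, we have $\pi(m,c)\lambda(a)=\lambda(p(m)a)$. For $(x,t)\in L$ we have $\|\lambda_2(a_0)_t\|_x=\|a_0\|_x$. Hence $\lambda$ is large by Lemma~\ref{l:large}(1), and $\pi$ is ample.

The surjection $E\to E_1$ has the $\KK_X$-contractible kernel $C_0((0,1))\otimes A\otimes\cO_2$. So $\xi_1$ lifts to some $\xi'\in\KK_X(A,E)$. The map $(\pi,p)\colon E\to E_\theta$ is the orthogonal sum of $E\to E_1\subseteq E_\theta$ and a map that factors through a cone. Thus $(\pi,p)_*\xi'=\xi$.

By Lemma~\ref{l:split} there is a splitting $s\colon A\to E^\sigma$ with $[s]=j_*\xi'$. Let $\pi^\sigma$ be as in Proposition~\ref{p:absorb}. It sends the ideal of $E^\sigma$ into $J$, so $(\pi^\sigma,p)$ maps $E^\sigma$ into $E_\theta$. Then $\phi=\pi^\sigma s$ is an ample lift of $\theta$, and $[(\phi,\id)]=(\pi^\sigma,p)_*j_*\xi'=\xi$.
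\end{proof}

\subsection{From asymptotic morphisms to $*$-homomorphisms}

A homeomorphism $r$ of $\R_+$ induces an automorphism $r^*$ of $B_\infty$. It preserves $J$ and $\widehat B$, and it induces the identity on $B$ and on $M_B$. The next lemma is \cite[Proposition~1.3.7]{Ph}, attributed there to Kirchberg, with added control in $\mu$.

\begin{lemma}\label{l:repar}
Let $\phi\colon A\to\widehat B$ be a $*$-homomorphism. Suppose that each $r^*\phi$ is conjugate to $\phi$ by a unitary in $1+J$. Then $\Ad(v)\phi(A)\subseteq\iota(B)$ for some unitary $v\in1+\widehat B$.
\end{lemma}

\begin{proof}
Choose paths $\phi_t(a)$ representing $\phi(a)$. Let $\cF\subseteq A$ be finite and $\eps>0$. We claim that on every interval $[s,s']$ with $s$ large enough there is a continuous path of unitaries $w(t)\in1+B$ with
\[
w(s)=1,\qquad\mu(w(t)-1)<\eps,\qquad\|w(t)\phi_t(a)w(t)^*-\phi_s(a)\|<\eps\quad(a\in\cF).
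\]
Otherwise this fails on intervals $[s_n,s_n']$ with $s_n'+1<s_{n+1}$. Choose $r$ that fixes each $s_n$ and contracts $[s_n,s_n']$ so much that $\|\phi_{r(t)}(a)-\phi_{s_n}(a)\|<1/n$ on this interval for $a\in\cF$. Let $u(t)$ be a unitary path representing $u\in1+J$ with $\Ad(u)\phi=r^*\phi$. For large $n$ the path $u(s_n)^*u(t)$ has the stated properties on $[s_n,s_n']$, a contradiction.

Apply the claim with $\eps=2^{-n}$ to increasing finite sets $\cF_n$ with dense union. We obtain $t_n\nearrow\infty$ and paths $w_n$ on $[t_n,t_{n+1}]$. Put $v=1$ on $[0,t_1]$ and $v(t)=v(t_n)w_n(t)$ on $[t_n,t_{n+1}]$. Then $v$ is $\mu$-Cauchy, and $v(t)\phi_t(a)v(t)^*$ converges in norm for all $a$.
\end{proof}

\begin{theor}\label{t:exist}
In Theorem~\ref{t:lift}, suppose that the image of $\xi$ in $\KK_X(A,\widehat B)$ is $\iota_*\kappa$ for some $\kappa\in\KK_X(A,B)$. Then $\Ad(v)\phi=\iota\phi_0$ for a unitary $v\in1+\widehat B$ and a $*$-homomorphism $\phi_0\colon A\to B$. Moreover $[\phi_0]=\kappa$, and $\phi_0$ is injective on every fiber.
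\end{theor}

\begin{proof}
Fix $r$. Choose a separable $r^*$-invariant $X$-subalgebra $D\subseteq\widehat B$ containing $\iota(B)$ and $\phi(A)$, with $[\phi]=\iota_*\kappa$ in $\KK_X(A,D)$. The Cuntz pair $(\id,r^*)$ defines a class in $\KK_X(D,D\cap J)$ whose restriction to $B$ is zero. Its product with $[\phi]$ is $[\phi,r^*\phi]$, which therefore vanishes. As $r^*\phi$ is ample, Theorem~\ref{t:uniq} and Lemma~\ref{l:repar} give $v$ and $\phi_0$.

After enlarging $D$ we have $\iota_*[\phi_0]=\iota_*\kappa$ in $\KK_X(A,D)$. The inclusion $D\subseteq B_\infty$ is an approximately $X$-equivariant asymptotic morphism from $D$ to $B$, and it is a left inverse of $\iota$ in $E$-theory. By (K1), $[\phi_0]=\kappa$.

Since the fibers are simple, it remains to see that $\phi_0$ is nonzero at each $x\in X$. For $x\in F$ this holds because $\theta$ is tracially full. If $\phi_0$ vanished at $x\in U$, then so would $\phi$ and the large map witnessing that $\phi$ is ample. Then $J$ would vanish at $x$, which is impossible since $\iota(B(U))\subseteq J$.
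\end{proof}

\section{Classification using $\KK_X$ and the tracial completion}

We now prove the main theorem. For $*$-homomorphisms $\phi,\psi\colon A\to B$, write $\phi\approx\psi$ if $\iota\phi$ and $\iota\psi$ are conjugate by a unitary in $1+\widehat B$. This equivalence relation is compatible with composition on either side. It implies asymptotic unitary equivalence, and hence $[\phi]=[\psi]$.

Call $\phi$ a \emph{weak equivalence} if it is injective on every fiber, $[\phi]$ is invertible, and $\alpha_B\phi=\Theta\alpha_A$ for some isomorphism $\Theta\colon M_A\to M_B$. The first half of the next proof follows the scheme of \cite{S2}. The second half is an asymptotic form of \cite[Proposition~2.3.5]{R2}; compare \cite{Sz2}.

\begin{propo}\label{p:rigid}
If $\phi\colon A\to B$ is a weak equivalence, then $\phi\approx\Phi$ for some isomorphism $\Phi$.
\end{propo}

\begin{proof}
Put $\theta=\Theta^{-1}\alpha_B\colon B\to M_A$. Then $(\iota,\phi)$ maps $A$ into $E_\theta\subseteq\widehat A\oplus B$. Let $\xi=(\iota,\phi)_*[\phi]^{-1}\in\KK_X(B,E_\theta)$. Its two coordinates are $\iota_*[\phi]^{-1}$ and $[\id_B]$. By Theorems~\ref{t:lift} and~\ref{t:exist}, $\theta$ has an ample lift $\widehat\psi$ with $[(\widehat\psi,\id)]=\xi$, and this lift is conjugate in $1+\widehat A$ to $\iota\psi$ for a weak equivalence $\psi\colon B\to A$.

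The maps $(\widehat\psi\phi,\phi)$ and $(\iota,\phi)$ have the same class in $\KK_X(A,E_\theta)$. As $E_\theta$ splits, $\KK_X(A,J_A)$ injects into this group. Hence $[\widehat\psi\phi,\iota]=0$ in $\KK_X(A,J_A)$. The map $\iota$ is ample by Lemma~\ref{l:large}(1), and $\widehat\psi\phi$ is ample because $\phi$ is injective on fibers. Theorem~\ref{t:uniq} gives $\psi\phi\approx\id_A$. The same argument applied to $\psi$ gives $\phi'$ with $\phi'\psi\approx\id_B$. Then $\phi'\approx\phi'\psi\phi\approx\phi$, so $\phi\psi\approx\id_B$.

Choose $\mu$-Cauchy unitary paths with $\Ad(u_t)\psi\phi\to\id_A$ and $\Ad(v_t)\phi\psi\to\id_B$. The path $y_t=v_t\phi(u_t)^*$ is $\mu$-Cauchy, and
\[
y_t\phi(a)y_t^*\to\phi(a),\qquad\|y_t^*by_t-\phi(u_t\psi(b)u_t^*)\|\to0\qquad(a\in A,\ b\in B).
\]
Let $(b_i)$ be dense in $B$. We choose unitaries $w_n$ and increasing finite sets $\cF_n\subseteq A$ with dense union by induction. Given $\cF_n$, choose $s$ so that for $t\ge s$ the unitary $z_n(t)=y_s^*y_t$ commutes with $\phi(\cF_n)$ up to $2^{-n}$ and has $\mu(z_n(t)-1)<2^{-n}$. By the second limit above, we can choose $s'>s$ so that, with $w_n=z_n(s')$, each of the elements $(w_1\cdots w_n)^*b_i(w_1\cdots w_n)$, $i\le n$, is within $2^{-n}$ of some $\phi(a_{i,n})$. Include these $a_{i,n}$ in $\cF_{n+1}$.

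The paths $w_1\cdots w_{n-1}z_n(t)$, $s\le t\le s'$, concatenate to a $\mu$-Cauchy unitary path $w(t)$. The maps $\Ad(w(t))\phi$ converge pointwise to an injective $*$-homomorphism $\Phi\approx\phi$. It is surjective because $\|\Phi(a_{i,n})-b_i\|\le2^{1-n}$.
\end{proof}

\begin{theor}\label{t:main}
Let $X$ be a second countable locally compact Hausdorff space, and let $A$ and $B$ be separable, nuclear, stable, $\cZ$-stable, tight $X$-algebras. Let $\kappa\in\KK_X(A,B)$ be invertible and let $\Theta\colon M_A\to M_B$ be an isomorphism. The following are equivalent.
\begin{itemize}
\item[(1)] $(\alpha_B)_*\kappa=[\Theta\alpha_A]$ in $\KK_X(A,M_B)$.
\item[(2)] There are an isomorphism $\Phi\colon A\to B$ over $X$ and a unitary $v\in1+M_B$ with $[\Phi]=\kappa$ and $\alpha_B\Phi=\Ad(v)\Theta\alpha_A$.
\end{itemize}
In particular, $A\cong B$ over $X$ if and only if there is a pair $(\kappa,\Theta)$ satisfying \textup{(1)}.
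\end{theor}

\begin{proof}
Inner automorphisms act trivially on $\KK_X$, so (2) implies (1). Assume (1) and put $\theta=\Theta\alpha_A$. By the Mayer--Vietoris sequence, some $\xi\in\KK_X(A,E_\theta)$ has coordinates $\iota_*\kappa$ and $[\id_A]$. Theorem~\ref{t:exist} gives $\phi_0$, injective on fibers, such that $[\phi_0]=\kappa$ and $\alpha_B\phi_0$ is unitarily conjugate to $\theta$. Thus $\phi_0$ is a weak equivalence, and Proposition~\ref{p:rigid} gives (2). The last statement follows since an isomorphism $A\to B$ induces one of tracial completions.
\end{proof}

For unital algebras $X$ is compact, and we write $T(B)$ for the set of tracial states. The following version allows an extra tensor factor, which is needed in the next section.

\begin{corol}\label{c:unital}
Let $A,B\in\cH(X)$ be unital, and let $\kappa\in\KK_X(A,B)$ be invertible with $\kappa_*[1_A]=[1_B]$. Let $\Theta\colon M_A\to M_B$ be an isomorphism inducing an affine homeomorphism $\gamma\colon T(B)\to T(A)$. Suppose that $(\alpha_B)_*\kappa-[\Theta\alpha_A]$ maps to zero in $\KK_X(A,M_{B\otimes\cZ})$. Then there is an isomorphism $\Phi\colon A\to B$ over $X$ with $[\Phi]=\kappa$ and $\tau\circ\Phi=\gamma(\tau)$ for all $\tau\in T(B)$.
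\end{corol}

\begin{proof}
Put $C=\cZ\otimes\K$, and normalize traces at the projections $1\otimes1\otimes e_{11}$. The unit ball of $M_{A\otimes C}$ is the completion of that of $M_A\otimes C$ for the seminorm $\sup_{\tau\in T(A)}\mu_{\tau\otimes\mathrm{Tr}}$, and similarly for $B$. The map $\Theta\otimes\id_C$ preserves these seminorms, so it extends to an isomorphism $\Theta'\colon M_{A\otimes C}\to M_{B\otimes C}$. The pair $(\kappa\otimes\id_C,\Theta')$ satisfies Theorem~\ref{t:main}(1), as one sees by composing with the $\KK_X$-equivalence $A\to A\otimes C$.

By (Z2), the resulting isomorphism sends $1\otimes1\otimes e_{11}$ to a projection equivalent to $1\otimes1\otimes e_{11}$. Conjugating by a partial isometry gives an isomorphism $A\otimes\cZ\to B\otimes\cZ$ of class $\kappa\otimes\id_\cZ$. It induces $\gamma$, because $\mu_\tau(b)=\tau(b)$ for positive $b$ supported under a projection of trace one. Now use (Z3).
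\end{proof}

\section{A Universal Coefficient Theorem for the completion}

In this section we give conditions under which \eqref{e:comp} can be tested on $K_0$ of the fibers. We begin with the $K$-theory of $M_B$. The corresponding computation for $\varinjlim M_{B\otimes\cZ^{\otimes n}}$ is \cite[Proposition~4.6]{Gar}.

\begin{lemma}\label{l:kM}
If $B\in\cH(X)$ is unital and $T(B)\ne\emptyset$, then $K_0(M_B)\cong\Aff T(B)$ by evaluation of traces, and $K_1(M_B)=0$.
\end{lemma}

\begin{proof}
Write $M=M_B$. By \cite{ET}, $M$ has real rank zero and stable rank one, and its Murray--von Neumann semigroup is $\Aff(T(B))_+$. This gives $K_0(M)$. Also, every unitary of $M$ is a limit in the uniform $2$-norm of exponentials $e^{ih}$ with $h=h^*$ and $\|h\|\le\pi$ \cite[Proposition~2.1]{CETW}.

Let $u$ be a unitary in a corner $pMp$, and approximate $u+1-p$ by such an exponential. As $h^2\le\frac{\pi^2}4|e^{ih}-1|^2$, the element $h(1-p)$ is small in $2$-norm, so we may take $h\in pMp$. Then $v=e^{-ih}u$ is as close to $p$ in $2$-norm as we wish. Put $\delta=1/100$. By real rank zero, the hereditary subalgebra generated by $(|v-p|-\delta)_+$ contains a projection $p'$ with $\|(v-p)(p-p')\|<2\delta$. It satisfies $\tau(p')\le\delta^{-2}\|v-p\|_2^2$. Since $v-p$ is normal, $v$ is within $8\delta$ of $u'+p-p'$ for a unitary $u'\in p'Mp'$.

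Start with a unitary $u_0\in M$ and iterate. We get projections $1=p_0\ge p_1\ge\cdots$ with $\tau(p_k)\le2^{-k}$ for all $\tau$, unitaries $u_k\in p_kMp_k$, and self-adjoint $h_k,h_k'\in p_kMp_k$ of norm at most $\pi$, such that
\[
u_k=e^{ih_k}e^{ih_k'}(u_{k+1}+p_k-p_{k+1}).
\]
Choose partial isometries $w_k$, $k\ge1$, with $w_k^*w_k=p_k$ and orthogonal ranges. Then $(c_k)\mapsto\sum w_kc_kw_k^*$, summed in $2$-norm, is a $*$-homomorphism $\prod_{k\ge1}p_kMp_k\to M$. Put $U_n=1+\sum_{k\ge n}w_k(u_k-p_k)w_k^*$. Then $U_1$ is homotopic to $1+\sum_{k\ge1}w_k(u_{k+1}-p_{k+1})w_k^*$. The partial isometry $\sum_{k\ge1}w_{k+1}w_k^*$ shows that this unitary has the same class as $U_2$. Since $[U_1]=[u_1]+[U_2]$, we get $[u_0]=[u_1]=0$. By stable rank one, $K_1(M)=0$.
\end{proof}

\begin{propo}\label{p:uct}
Let $Y$ be totally disconnected, compact and metrizable. Let $A$ be a separable nuclear tight $Y$-algebra whose fibers satisfy the UCT and have torsion $K_1$. Let $N$ be a $Y$-algebra such that $K_1(N)=0$ and $K_0(N)$ is a rational vector space. Then $\KK_Y(A,N)\to\Hom(K_0(A),K_0(N))$ is injective.
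\end{propo}

\begin{proof}
Every separable subalgebra of $N$ lies in a separable $Y$-subalgebra that satisfies the same hypotheses and whose $K_0$-group injects into $K_0(N)$. So we may assume that $N$ is separable.

All ideals of $A$ satisfy the UCT \cite[Theorem~1.4]{D}. By \cite[Propositions~6.5 and~6.10]{DM}, $A$ is equivalent in $E$-theory over $Y$ to a limit of algebras $A_n$, each a finite sum of algebras $C(V)\otimes D$ with $V$ clopen and $D$ in the bootstrap class with finitely generated $K$-theory. The ordinary UCT gives
\[
E_i(Y;A_n,N)=\Hom_{C(Y,\Z)}(K_i(A_n),K_0(N)),\qquad i=0,1.
\]
The module $K_1(A)$ has torsion stalks, so it is torsion by compactness. As $K_1(A_n)$ is a finitely generated module, its image in $K_1(A_l)$ is torsion for large $l$. Thus $E_1(Y;A_l,N)\to E_1(Y;A_n,N)$ is zero for large $l$, and the $\varprojlim^1$ term of the Milnor sequence vanishes. A class that vanishes on $K_0(A)$ restricts to zero on every $A_n$, and is therefore zero.
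\end{proof}

To pass to arbitrary $X$ we use a random section of a totally disconnected cover, an idea borrowed from Milutin's lemma on averaging operators.

\begin{theor}\label{t:pairing}
Let $X$ be compact and metrizable and let $A,B\in\cH(X)$ be unital. Suppose that every stably finite fiber of $A$ satisfies the UCT and has torsion $K_1$. Let $\kappa\in\KK_X(A,B)$ be invertible with $\kappa_*[1_A]=[1_B]$. Let $\gamma\colon T(B)\to T(A)$ be an affine homeomorphism such that, for every $x$, $\gamma(T(B(x)))=T(A(x))$ and
\[
\tau(\kappa_x(c))=\gamma(\tau)(c)\qquad(\tau\in T(B(x)),\ c\in K_0(A(x))).
\]
Then $\kappa$ and $\gamma$ are induced by an isomorphism $A\to B$ over $X$.
\end{theor}

\begin{proof}
If $F=\emptyset$, the completions are zero and Corollary~\ref{c:unital} applies. Otherwise $\gamma$ is induced by a $*$-isomorphism $\Theta\colon M_A\to M_B$ \cite[Theorem~9.13]{TC}. For $f\in C(X)$, the element $\Theta(\alpha_A(f))-\alpha_B(f)$ is central and is annihilated by every extremal trace, so it is zero. Thus $\Theta$ is $C(X)$-linear. Put $\Delta=(\alpha_B)_*\kappa-[\Theta\alpha_A]$. By Corollary~\ref{c:unital}, it suffices to show that $\Delta$ maps to zero in $\KK_X(A,M_{B\otimes\cZ})$.

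Embed $F$ in the compact group $G=(\R/\Z)^\N$. Let $\beta$ be a continuous map of the Cantor set $C$ onto $G$, with Borel section $s$. Put
\[
Y=\{(c,c')\in C^2:\beta(c)+\beta(c')\in F\},
\]
and map $Y$ to $X$ by $(c,c')\mapsto\beta(c)+\beta(c')$. Let $A_Y,B_Y\in\cH(Y)$ be the pullbacks of $A$ and $B$. The pullback of $M_B$ maps canonically to $M_{B_Y}$, so $\Delta$ gives a class $\Delta_Y\in\KK_Y(A_Y,M_{B_Y})$. Every extremal trace of $B_Y$ factors through a fiber. Hence the hypothesis on the pairing and Lemma~\ref{l:kM} show that $\Delta_Y$ vanishes on $K_0$. By Proposition~\ref{p:uct}, $\Delta_Y=0$. Composing with $A\to A_Y$, we see that $\Delta$ maps to zero in $\KK_X(A,M_{B_Y})$.

It remains to factor $M_B\to M_{B\otimes\cZ}$ through $M_{B_Y}$. Let $\mathcal R$ be the tracial von Neumann closure of $\cZ$, and fix a trace-preserving embedding $L^\infty(G)\subseteq\mathcal R$. For $g\in C(Y)$ and $x\in F$ define $\eta(g)(x)\in L^\infty(G)$ by
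\[
\eta(g)(x)(\omega)=g(s(\omega),s(x-\omega)).
\]
This is $2$-norm continuous in $x$. For product functions $g$ this is continuity of translation in $L^2(G)$, and the general case follows by density. By Kaplansky's theorem and a partition of unity, the bounded $2$-norm continuous functions $F\to\mathcal R$ form the algebra $M_{C(F)\otimes\cZ}$. We obtain a unital $C(X)$-linear $*$-homomorphism
\[
C(Y)\xrightarrow{\ \eta\ }M_{C(F)\otimes\cZ}\longrightarrow M_{B(F)\otimes\cZ}=M_{B\otimes\cZ}
\]
whose range commutes with $B$. It induces a unital $*$-homomorphism $B_Y\to M_{B\otimes\cZ}$. This map is contractive for the uniform $2$-norms, so it extends to $M_{B_Y}$, and the extension is the required factorization.
\end{proof}

\begin{corol}\label{c:af}
Let $A,B\in\cH(X)$ be unital. Suppose that their stably finite fibers satisfy the UCT and have real rank zero and torsion $K_1$. This holds if every fiber is an AF-algebra or a Kirchberg algebra. Then every invertible $\kappa\in\KK_X(A,B)$ that preserves the unit and induces an order isomorphism on $K_0$ of each fiber is induced by an isomorphism.
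\end{corol}

\begin{proof}
The tracial states of a fiber are the states of its $K_0$-group, so $\kappa$ gives affine homeomorphisms $\gamma_x\colon T(B(x))\to T(A(x))$. Regard $\Aff T(A)$ isometrically as a subspace of $\prod_{x\in F}\Aff T(A(x))$. Consider the sections $x\mapsto f(x)\widehat c(x)$, where $K\subseteq X$ is closed, $c\in K_0(A(K))$, and $f\in C(X,\R)$ is supported in $K$. The image of $K_0(A(x))$ is dense in $\Aff T(A(x))$, and an approximation at $x$ persists near $x$ by compactness of $T(A)$. A partition of unity shows that these sections span a dense subspace of $\Aff T(A)$. The same holds for $B$, and the $\gamma_x$ match the two families. So the $\gamma_x$ extend to an affine homeomorphism $T(B)\to T(A)$, and Theorem~\ref{t:pairing} applies.
\end{proof}

If $X$ is finite dimensional, $\cZ$-stability of the algebras in these results follows from that of their fibers \cite{HRW}.

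\section{Classification using ideal-related $K$-theory with coefficients}

Let $X$ be totally disconnected, compact and metrizable. The total $K$-theory $\uK(A)$ is then a module over the ring $C(X,\Lambda)$ of locally constant functions into the Bockstein operations, with stalks $\uK(A(x))$ \cite{DM}. The theorem of Gabe and Ruiz allows elementary fibers, which are not $\cZ$-stable. To include them we argue fiber by fiber, using the following known uniqueness statement.

\begin{itemize}
\item[(U)] Let $D$ be unital, simple, separable and nuclear and satisfy the UCT. Let $L_n,L_n'\colon D\to B_n$ be asymptotically multiplicative unital completely positive maps that eventually agree on each element of $\uK(D)$. Suppose either that $D$ and all $B_n$ are unital and simple of tracial rank zero, matrix algebras included, or that all $B_n$ are unital Kirchberg algebras. Then there are unitaries $u_n\in B_n$ with $\|u_nL_n(a)u_n^*-L_n'(a)\|\to0$ for all $a\in D$.
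\end{itemize}

The first case is \cite[Theorem~2.3]{L}. In the second, the induced $*$-homomorphisms into $\prod B_n/\bigoplus B_n$ agree on total $K$-theory by \cite[Theorem~4.10]{DE}, and hence in $KL$ by \cite{DL}. They are unital, full, nuclear and $\cO_\infty$-stable, so Kirchberg's uniqueness theorem \cite[Section~8]{G3} applies.

\begin{theor}\label{t:zero}
Let $A$ and $B$ be separable tight algebras over a totally disconnected compact metrizable space $X$. Suppose that every fiber is nuclear, satisfies the UCT, has real rank zero, and is either elementary or $\cZ$-stable. Let $\gamma\colon\uK(A)\to\uK(B)$ be a $C(X,\Lambda)$-isomorphism that is an order isomorphism on $K_0$ of each fiber. Then $\gamma$ is induced by an isomorphism over $X$ in each of the following cases.
\begin{itemize}
\item[(1)] $A$ and $B$ are stable.
\item[(2)] $A$ and $B$ are unital and $\gamma[1_A]=[1_B]$.
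\end{itemize}
\end{theor}

\begin{proof}
We start with (2). By the classification of simple algebras and their embeddings \cite[Theorems~A and~B]{CGSTW}, together with the models in \cite{EG}, each fiber is a Kirchberg algebra or has tracial rank zero, and there are isomorphisms $\phi_x\colon A(x)\to B(x)$ with $\uK(\phi_x)=\gamma_x$. For tuples $a\in A^k$ and $b\in B^k$ put
\[
d_x(a,b)=\inf_u\max_i\|u\phi_x(a_i(x))u^*-b_i(x)\|,\qquad d(a,b)=\sup_xd_x(a,b),
\]
where $u$ runs over the unitaries of $B(x)$.

We claim that if $\phi_x(a(x))=b(x)$ and $y_n\to x$, then $d_{y_n}(a,b)\to0$. Passing to subsequences, we may assume that the $B(y_n)$ are all finite or all infinite. In the first case $A(x)$ has a tracial state, so it has tracial rank zero. Choose unital completely positive lifts $L\colon A(x)\to A$ of the identity and $L'\colon A(x)\to B$ of $\phi_x$. The maps $c\mapsto\phi_{y_n}(L(c)(y_n))$ and $c\mapsto L'(c)(y_n)$ are asymptotically multiplicative. Each element of $\uK(A(x))$ is the germ of some $\zeta\in\uK(A)$, and both sequences eventually send it to $\gamma(\zeta)_{y_n}$. The claim follows from (U). Since unitaries lift to a neighborhood, the claim also holds when $\phi_x(a(x))$ and $b(x)$ are merely unitarily conjugate.

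Now suppose that $d(a,b)<\eps$, and let $a'\in A$ and $\delta>0$. For each $x$, choose $u$ witnessing $d_x(a,b)<\eps$ and lift $u\phi_x(a(x),a'(x))u^*$ to a tuple $(\tilde b,b')$ in $B$. By the claim, $\|\tilde b-b\|_y<\eps$ and $d_y((a,a'),(\tilde b,b'))<\delta/2$ on a clopen neighborhood of $x$. Patching over a finite clopen partition gives a tuple with
\[
\|\tilde b-b\|<\eps,\qquad d((a,a'),(\tilde b,b'))<\delta.
\]
The same statement holds with $A$ and $B$ interchanged.

Apply these two statements alternately, with summable tolerances, adjoining each member of fixed countable dense subsets of $A$ and $B$ infinitely often. In the limit we get dense sequences $(a_i)$ in $A$ and $(b_i)$ in $B$ with $d=0$ on all initial segments. Hence $\|P(a)\|_x=\|P(b)\|_x$ for each $*$-polynomial $P$ and each $x$. So $a_i\mapsto b_i$ extends to an isomorphism $\Phi$ over $X$, and each $\Phi_x$ is approximately unitarily equivalent to $\phi_x$. Thus $\uK(\Phi)$ and $\gamma$ agree on all stalks, and are equal.

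For (1), lift nonzero projections of the fibers locally and patch them to a full projection $p\in A$. Each germ of $\gamma[p]$ is the class of a nonzero projection. So in the same way we obtain a full projection $p'\in B$ with $[p']=\gamma[p]$. Apply (2) to $pAp$ and $p'Bp'$, and stabilize using Brown's theorem.
\end{proof}

We finish by showing that the hypothesis on $K_1$ in Theorem~\ref{t:pairing} and the hypothesis of real rank zero in Theorem~\ref{t:zero} cannot be omitted. In particular, the analogue over $X$ of the conjecture in \cite{S2}, that $\KK$, traces and their pairing classify, is false.

\begin{examp}\label{ex}
Let $D$ be a unital simple separable nuclear $\cZ$-stable UCT algebra with a unique trace, $(K_0(D),[1])=(\Z,1)$, and $K_1(D)=\Z$ generated by a unitary $u\in D$. Let $\det\colon U(\cZ)\to\R/\Z$ be the de la Harpe--Skandalis determinant. By \cite[Theorem~B]{CGSTW}, for each $t\in\R/\Z$ there is a unital embedding $\eta_t\colon D\to\cZ$ with $\det\eta_t(u)=t$. For a sequence $c=(c_n)$ in $\R/\Z$ put
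\[
A_c=\{((z_n),a)\in\ell^\infty(\cZ)\oplus D:\|z_n-\eta_{c_n}(a)\|\to0\}.
\]
This is a unital member of $\cH(\widetilde\N)$, and a split extension of $D$ by $c_0(\cZ)$. Its tracial states correspond to the probability measures on $\widetilde\N$. We have $K_0(A_c)=C(\widetilde\N,\Z)[1]$, and $K_1(A_c)=\Z$ is supported at $\infty$ and generated by $u_c=((\eta_{c_n}(u)),u)$. By the universal coefficient theorem \cite[Corollary~6.10]{GR}, any two of these algebras are $\KK_{\widetilde\N}$-equivalent by a class that preserves the unit, the order and the pairing in each fiber.

Take $c=(0,0,\dots)$ and $c'=(0,\frac12,0,\frac12,\dots)$. An isomorphism $A_c\to A_{c'}$ would send $u_c$ to a unitary $w$ with $[w]=\pm[u_{c'}]$ and $\det w(n)=0$ for all $n\in\N$. Then $w^{\mp1}u_{c'}$ would have trivial $K_1$-class, so it would be a product of exponentials in a matrix algebra over $A_{c'}$. The traces of the fibers vary continuously, so its determinants would converge as $n\to\infty$. But these determinants are the $c_n'$. Hence $A_c\not\cong A_{c'}$.
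\end{examp}

\end{document}
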